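\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fri}{\mathfrak i}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}

\title[Torus fibrations on collapsed five-manifolds]
{Torus fibrations on collapsed five-manifolds\\
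-Existence theorem and the gap conjecture for the minimal volume-}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed five-manifold with an F-structure of positive rank has a polarized F-structure, and hence a compatible fibration by flat manifolds. As an application we prove Gromov's gap conjecture for the minimal volume in dimension five. More strongly, a closed five-manifold with bounded sectional curvature and sufficiently small injectivity radius has zero minimal volume. Five is the largest dimension in which this stronger statement is true.
\end{abstract}

\maketitle

\section{Introduction}

A family of tori on a manifold can appear in two forms. It can be the family of orbits of an action, where the dimension of the orbits drops along a singular set. It can also be a system of foliations with compact leaves, defined on the members of an open covering and nested on the overlaps. The second form is the one along which an operator or a metric can be deformed without changing its local nature, and many vanishing theorems begin with a passage from the first form to the second.

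The localization of index by Fujita, Furuta and Yoshida \cite{FFY1,FFY2,FFY3} is an example. Its geometric input is a system of foliations called a {\it compatible fibration}. In \cite[Subsection~2.3]{FFY3} such a system is constructed from a global torus action without fixed points: one fixes a rational metric on the torus and replaces the torus, near each orbit, by the orthogonal complement of a stabilizer.

In Riemannian geometry torus actions usually exist only locally. Cheeger and Gromov \cite{CG1,CG2} showed that a closed manifold with sectional curvature $|K|\le 1$ and sufficiently small injectivity radius has a system of local torus actions whose orbits have positive dimension, an {\it F-structure of positive rank}. The structure is {\it polarized} when the actions are locally free, and then its orbits form a compatible fibration. Because of monodromy there is in general no global rational metric, and the construction by orthogonal complements is not available. It can really be impossible to polarize: by an example of Januszkiewicz \cite[Example~1.9]{CG1}, a manifold with an F-structure of positive rank can have a non-zero Pontryagin number, while a manifold with a polarized one cannot.

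This difference is the main difficulty in a conjecture of Gromov. The {\it minimal volume} $\MinVol(M)$ of a closed manifold is the infimum of the volumes of the metrics with $|K|\le 1$ \cite{Gromov}. It vanishes if $M$ has a polarized F-structure \cite{CG1}. The {\it gap conjecture} asserts that there is $v_n>0$ such that $\MinVol(M^n)<v_n$ implies $\MinVol(M^n)=0$; see the survey \cite{Rong2}. In dimension three every F-structure of positive rank contains a polarized one, which settles the conjecture. Rong \cite{Rong1} proved it in dimension four. Cheeger and Rong \cite{CR} obtained a polarized structure in every dimension when the volume is small compared with a given bound on the diameter. In dimension five, Paternain and Petean \cite{PP} constructed polarized structures on many simply connected manifolds. As far as we know, the conjecture has not been established in any dimension greater than four; compare the account in \cite{Song}.

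In this paper we prove that every closed five-manifold with an F-structure of positive rank has a polarized F-structure (Theorem~\ref{main}). No assumption is made on the volume, the diameter or the fundamental group. Like \cite{Rong1}, the proof modifies the structure near its singular set, but it uses no metric estimate. In general the given structure has no polarized substructure, and new symmetries have to be created. The obstruction lies on a three-manifold of singular circle orbits. We concentrate it on the level set of a function, which is a union of tori and Klein bottles. Such a surface has one more direction of symmetry than the given structure provides, and this direction removes the obstruction.

As an application we obtain the gap conjecture in dimension five, in the stronger form that small injectivity radius already forces zero minimal volume (Theorem~\ref{gap}). We also show that this stronger form holds exactly in dimensions $1$, $2$, $3$ and $5$ (Theorem~\ref{dimensions}). We prove nothing about the gap conjecture itself in dimensions six and higher.

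Manifolds are smooth and need not be orientable. In Section~2 we recall F-structures and their relation to compatible fibrations. In Section~3 we describe the singular orbits and give two ways of changing a structure near them. In Section~4 we prove the existence theorem. In Section~5 we give the applications to the minimal volume.

\section{F-structure and compatible fibration}

In this section we recall the notion of F-structure, in its description by atlases \cite[Section~1]{CG1}. Let $M$ be a closed $n$-manifold.

\subsection{Chart}

\begin{definition}\label{chart}
A {\it chart of rank $k\ge1$} is a pair $(U,\ft)$ of an open subset $U\subset M$ and a locally constant sheaf $\ft$ of $k$-dimensional spaces of vector fields on $U$ with the following property. Each point of $U$ has an open neighborhood $V\subset U$ and a connected finite normal covering $\tilde V\to V$ on which the pull-back of $\ft$ is constant and consists of the fundamental vector fields of an effective action of a $k$-dimensional torus $T$.
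\end{definition}

The images of the $T$-orbits are the {\it orbits} of $\ft$. A subset of $U$ is {\it saturated} if it is a union of orbits. The restriction of a chart to a saturated open subset is a chart. For $x\in U$ we denote by $\fri_x\subset\ft_x$ the space of fields vanishing at $x$. The point $x$ is {\it singular} if $\fri_x\ne0$, and the chart is {\it regular} if it has no singular point.

The covering group $\Gamma$ of $\tilde V\to V$ normalizes $T$, so $T\Gamma$ is a compact group acting on $\tilde V$. Averaging over these groups gives $\ft$-invariant cut-off functions, partitions of unity and Riemannian metrics on $U$. The saturation $\Sat(C)$ of a subset $C\subset U$ is open if $C$ is open and compact if $C$ is compact. The monodromy of $\ft$ along an orbit is finite.

The fields $X$ with $\exp X\in\Gamma$ form a lattice in $\ft$. They are the fields whose time-one map, obtained by continuing $X$ along its own flow lines, is the identity of $M$ near the given point. Hence they form a locally constant subsheaf $\Lambda\subset\ft$ independent of $\tilde V$. We call a subsheaf of $\ft$ {\it rational} if it is locally constant and spanned by elements of $\Lambda$. A non-zero rational subsheaf on a saturated open set defines a chart, and conversely the sheaf of any chart contained in $\ft$ is rational. Along an orbit the isotropy spaces form a rational subsheaf $\fri$.

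\begin{lemma}\label{complement}
Let $\mathfrak a\subset\mathfrak b$ be rational subsheaves of $\ft$ along an orbit. Then $\mathfrak a$ has a rational complement in $\mathfrak b$.
\end{lemma}

\begin{proof}
Average a rational inner product over the finite monodromy group and take the orthogonal complement.
\end{proof}

Let $Y\subset U$ be a saturated submanifold. Over a compact part of $Y$, the normal exponential map of an invariant metric identifies a small disc bundle with a tube in $U$. It identifies $\ft$ with a sheaf of vector fields which are linear on the fibers, preserve the norm and project to $Y$. A rational subsheaf $\fq$ along $Y$ extends uniquely over the tube. If $\fq\cap\fri=0$ along $Y$, then the extension is regular, because its non-zero sections have non-zero projections to $Y$.

\subsection{F-structure}

\begin{definition}\label{F}
Two charts $(U,\ft)$ and $(U',\ft')$ are {\it compatible} if $U\cap U'$ is saturated for both of them, and on $U\cap U'$ one of the two sheaves contains the other. An {\it F-structure of positive rank} is a finite family of mutually compatible charts which cover $M$ and have no zero-dimensional orbit. It is {\it polarized} if all the charts are regular.
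\end{definition}

The usual definition of positive rank asks only that the largest chart at each point has an orbit of positive dimension there. Deleting the zero-dimensional orbits from each chart gives the form above. From now on all F-structures have positive rank.

Compatible charts of the same rank agree on their overlap, and we unite them whenever it is convenient. Thus an F-structure is a list $(U_k,\ft_k)$, where $\ft_k$ has rank $k$, some $U_k$ may be empty, and $\ft_k\subset\ft_l$ on $U_k\cap U_l$ for $k<l$.

A {\it compatible fibration} \cite[Definition~2.1]{FFY3} is an open covering whose members carry foliations with compact leaves of finite holonomy, such that a leaf meeting a member is contained in it. The orbits of a regular chart are the leaves of such a foliation, and they are flat manifolds. Hence a polarized F-structure defines a compatible fibration.

\begin{definition}
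A {\it refinement} of an F-structure is an F-structure obtained by restricting the given charts to saturated open subsets and adding regular charts whose sheaves are subsheaves of the given ones.
\end{definition}

If the chart of rank $k$ is regular, then it is still regular after a refinement. We will use the following two operations. The first one is standard.

\begin{lemma}\label{shrink}
There are open sets $U_k'$ with $\overline{U'_k}\subset U_k$ such that the charts $(U'_k,\ft_k)$ form an F-structure.
\end{lemma}

\begin{proof}
Choose open sets $O_k$ which cover $M$ and satisfy $\overline{O_k}\subset U_k$. Suppose that mutually compatible charts $(U_l',\ft_l)$ have been constructed for $l>k$. Put
\[
O^k=\Sat_k(O_k),\qquad O^l=O^{l-1}\cup\Sat_l(O^{l-1}\cap U'_l)\quad(l>k),
\]
where $\Sat_l$ is the saturation for $\ft_l$, and let $U'_k$ be the last of these open sets. Each $O^l$ has compact closure in $U_k$, since the $\ft_l$-saturation of a compact subset of $U_k\cap U_l$ is a compact subset of $U_k\cap U_l$. The set $O^l\cap U'_l$ is $\ft_l$-saturated. The set added at a later step $m>l$ is a $\ft_m$-saturated subset of $U_m'$, so it is $\ft_k$-saturated and its intersection with $U'_l$ is $\ft_l$-saturated. Therefore $(U_k',\ft_k)$ is a chart compatible with those already constructed.
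\end{proof}

\begin{lemma}\label{delete}
Let $C\subset U_k$ be a $\ft_k$-saturated set which does not meet $U_l$ for $l>k$. Let $j\le k$ and suppose that $C\cap U_j$ is closed in $U_j$. Then $(U_j\setminus C,\ft_j)$ is a chart compatible with the other charts.
\end{lemma}

\begin{proof}
For $i\le k$ the set $C\cap U_i$ is $\ft_i$-saturated, and for $i>k$ it is empty.
\end{proof}

\section{Singular orbits}

In this section we study the singular set $S\subset U_k$ of the chart of rank $k$. It is closed in $U_k$ and saturated. We fix a $\ft_k$-invariant metric on $U_k$.

\subsection{Local model}

Let $O$ be a singular orbit of dimension $h$, so that $1\le h<k$. The isotropy algebra $\fri$ generates a torus of dimension $k-h$. This torus acts trivially on the tangent space of $O$, and hence effectively on the normal space. Thus
\begin{equation}\label{slice}
2(k-h)\le n-h.
\end{equation}
We call $O$ {\it special} if the torus fixes no non-zero normal vector, and {\it ordinary} otherwise.

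The special orbits form a locally finite family in $U_k$. In fact, in a tube around any orbit the radial direction is normal to the orbits and is fixed by the isotropy, so that only the central orbit can be special.

For $n=5$ the inequality \eqref{slice} leaves the following cases.
\[
\begin{array}{c|c|c|l}
k&h&\dim\fri&\text{type of the orbit}\\ \hline
4&3&1&\text{special}\\
3&2&1&\text{ordinary}\\
3&1&2&\text{special}\\
2&1&1&\text{special or ordinary}
\end{array}
\]
At an ordinary orbit the isotropy circle rotates exactly one normal plane. Near such an orbit, $S$ is therefore a three-dimensional submanifold, and $\fri$ is a rational line in $\ft_k$ along $S$.

\subsection{Removing the special orbits}

\begin{lemma}\label{special}
Suppose that the charts of rank greater than $k$ are regular. Then there is a refinement in which $\ft_k$ has no special orbit and $S$ does not meet $\overline{U_l}$ for $l>k$.
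\end{lemma}

\begin{proof}
For $l>k$ the set $S$ does not meet $U_l$, since $\ft_k\subset\ft_l$ on the overlap. After applying Lemma~\ref{shrink}, it does not meet $\overline{U_l}$, and there are only finitely many special orbits in $U_k$.

For each special orbit $O$ take an open tube $N$ around $O$ with $\overline N\subset U_k$. We take the closures of these tubes disjoint from each other and from the $U_l$ with $l>k$. By Lemma~\ref{complement} there is a rational complement $\fp$ of $\fri$ along $O$, and it defines a regular chart $(N,\fp)$ of rank less than $k$. Delete $O$ from $U_k$, delete $\overline N$ from each $U_j$ with $j<k$, and add $(N,\fp)$. The resulting charts cover $M$. Among the old charts, the new one meets only that of rank $k$, in the saturated set $N\setminus O$. Together with Lemma~\ref{delete} this shows compatibility.
\end{proof}

\subsection{Replacement along the singular set}\label{setting}

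Let $n=5$ and $k\in\{2,3\}$. Suppose that the charts of rank greater than $k$ are regular and that the conclusion of Lemma~\ref{special} holds. Then $S$ is a three-manifold, in general not compact. The part of $S$ which is not covered by smaller charts,
\[
A=S\setminus\bigcup_{j<k}U_j,
\]
is compact, since it is the intersection of $S$ with the compact subset $M\setminus\bigcup_{j\ne k}U_j$ of $U_k$.

Take a compactly supported invariant function $f$ on $U_k$ which is equal to $1$ near $A$, and a regular value $a\in(0,1)$ of $f|_S$. Then
\[
Z=S\cap\{f\ge a\}
\]
is a compact saturated three-manifold with boundary which contains $A$ in its interior. Each component $B$ of $\partial Z$ is contained in a single $U_{j(B)}$ with $j(B)<k$. For $k=2$ this is clear, and for $k=3$ it holds because $B$ is a single orbit.

The flow of $\nabla f/|\nabla f|^2$ on $S$ gives an invariant collar $\partial Z\times[0,4]\subset Z$, with $\partial Z=\partial Z\times\{0\}$. We take it so short that it is disjoint from $A$ and $B\times[0,4]\subset U_{j(B)}$ for each $B$. We put
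\[
Z_t=Z\setminus\bigl(\partial Z\times[0,t)\bigr)\qquad(0<t\le4).
\]

Let $\nu$ be the normal bundle of $S$. For $E\subset Z$ we denote by $N(E)$ and $\bar N(E)$ the images under the exponential map of the open and the closed $\varepsilon$-disc bundles of $\nu|_E$. We take $\varepsilon$ so small that the following conditions hold.
\begin{enumerate}
\item $\bar N(Z)$ is an embedded disc bundle in $U_k$, and $\bar N(Z)\cap S=Z$.
\item $\bar N(Z)$ does not meet $U_l$ for $l>k$.
\item $\bar N(B\times[0,4])\subset U_{j(B)}$ for each $B$.
\end{enumerate}

\begin{lemma}\label{replace}
Let $\{E_i\}$ be a finite open covering of $\Int Z_2$, and let $(N(E_i),\fq_i)$ be mutually compatible charts without zero-dimensional orbits. Suppose that each of them is compatible with $(U_k\setminus S,\ft_k)$ and with all the charts $(N(B\times(0,3)),\ft_{j(B)})$. Then the following charts form an F-structure on $M$.
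\begin{enumerate}
\item[(a)] $(U_l,\ft_l)$ for $l>k$.
\item[(b)] $(U_k\setminus S,\ft_k)$.
\item[(c)] $(U_j\setminus\bar N(Z_1),\ft_j)$ for $j<k$.
\item[(d)] $(N(B\times(0,3)),\ft_{j(B)})$ for the components $B$ of $\partial Z$.
\item[(e)] $(N(E_i),\fq_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $Z_1$ lies in a chart (d) or (e), and any other point of $\bar N(Z_1)$ lies in (b). A point outside $\bar N(Z_1)\cup S$ remains in its original charts. A point of $S\setminus Z_1$ is not in $A$, so it lies in a chart (c). Thus the charts cover $M$.

The charts (a), (b) and (c) are mutually compatible by Lemma~\ref{delete}. A chart (d) is the restriction of an old chart to a $\ft_k$-saturated open subset of $U_k$ which misses the charts (a). Hence it is compatible with (a), (b), (c) and with the other charts (d). The charts (e) do not meet (a) or (c), and the remaining cases are our assumptions.
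\end{proof}

\section{Existence theorem for compatible fibrations}

In this section we prove our main theorem.

\begin{theorem}\label{main}
Let $M$ be a closed five-manifold with an F-structure of positive rank. Then $M$ has a polarized F-structure, and in particular a compatible fibration. The new structure can be taken so that, outside a tubular neighborhood of finitely many disjoint tori and Klein bottles, its sheaves are subsheaves of the given ones.
\end{theorem}

\subsection{Key propositions}

The theorem follows from two propositions, in which $n=5$.

\begin{proposition}\label{rank3}
If the charts of rank greater than $3$ are regular, then there is a refinement in which the chart of rank $3$ is also regular.
\end{proposition}

\begin{proposition}\label{rank2}
If the charts of rank greater than $2$ are regular, then $M$ has an F-structure in which all the charts of rank different from $3$ are regular. Outside a tubular neighborhood of finitely many disjoint tori and Klein bottles, its sheaves are subsheaves of the given ones.
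\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main} assuming the propositions]
By \eqref{slice}, charts of rank greater than $4$ are regular. A chart of rank $1$ is regular because it has no zero-dimensional orbit. All singular orbits of the chart of rank $4$ are special, so Lemma~\ref{special} makes this chart regular. Next we apply Proposition~\ref{rank3}, and then Proposition~\ref{rank2}. Now only the chart of rank $3$ can have singular points. We apply Proposition~\ref{rank3} once more. Since a refinement keeps regular charts regular, the result is polarized. All the steps except Proposition~\ref{rank2} are refinements, which gives the last assertion.
\end{proof}

\subsection{Proof of the key proposition: the case of rank three}

Let $O$ be an ordinary singular orbit of $\ft=\ft_3$. It is a closed surface. We call a non-zero rational subsheaf $\fq\subset\ft$ along $O$ {\it transverse} if $\fq\cap\fri=0$.

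\begin{lemma}\label{chain}
\begin{enumerate}
\item Every rational subsheaf $\mathfrak b\subset\ft$ along $O$ which is not contained in $\fri$ contains a transverse line.
\item For any two transverse lines $\fl$ and $\fl'$ there is a sequence of transverse subsheaves $\fl=\fq_0,\fq_1,\ldots,\fq_r=\fl'$ in which, of any two consecutive terms, one contains the other.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\ft/\fri$ consists of commuting vector fields which span $TO$, and its monodromy is finite. So it is the sheaf of parallel fields of a flat metric, and its monodromy is the holonomy of that metric. The holonomy group of a closed flat surface is trivial or is generated by one reflection. Hence $\ft/\fri$ is the direct sum of two rational lines, each preserved by the monodromy.

(1) The image of $\mathfrak b$ in $\ft/\fri$ is such a line or is the whole of $\ft/\fri$. In either case it contains a rational line preserved by the monodromy. In the inverse image of this line in $\mathfrak b$, take a rational complement of $\mathfrak b\cap\fri$ by Lemma~\ref{complement}.

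(2) If $\fl$ and $\fl'$ have different images in $\ft/\fri$, then $\fl+\fl'$ is transverse and we take $\fl\subset\fl+\fl'\supset\fl'$. If they have the same image, then one of the two lines above differs from it. We lift that line to a transverse line $\mathfrak m$ as in (1), and take
\[
\fl\subset\fl+\mathfrak m\supset\mathfrak m\subset\mathfrak m+\fl'\supset\fl'. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rank3}]
We apply Lemma~\ref{special} with $k=3$ and use the notation of Subsection~\ref{setting}. The orbits in $Z$ have codimension one. By the slice theorem, an interior orbit is either two-sided, with an invariant product neighborhood in $Z$, or one-sided, with all nearby orbits two-sided. In particular the orbit space of $Z$ is a compact one-manifold with boundary.

By Lemma~\ref{chain}~(1), each orbit has a saturated neighborhood in $Z$ over which there is a rational line different from $\fri$. Over a collar $B\times[0,4]$ we can take this line inside $\ft_{j(B)}$, because $\ft_{j(B)}$ has no zero-dimensional orbit and so is not contained in $\fri$. By compactness we can cut $Z$ along finitely many two-sided orbits into pieces, each of which has such a line on a neighborhood. We arrange that the collars $B\times[0,4]$ are among the pieces, with the lines just chosen.

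Let $O$ be one of the cutting orbits, and let $O\times(-\delta,\delta)$ be an invariant product neighborhood of it. We take these neighborhoods mutually disjoint and disjoint from $\partial Z\times[0,3]$. The lines of the two adjacent pieces are transverse lines along $O$. Join them by a sequence $\fq_0,\ldots,\fq_r$ as in Lemma~\ref{chain}~(2), and extend each $\fq_i$ over the product neighborhood. Cover $(-\delta,\delta)$ by open intervals $J_0,\ldots,J_r$, in this order, such that only consecutive ones meet. We use $\fq_i$ over $O\times J_i$, and over the rest of each piece we keep the line of that piece.

This gives a finite covering of $\Int Z_2$ by saturated open sets $E_i$. Each of them carries a rational subsheaf of $\ft_3$ which meets $\fri$ trivially, and these subsheaves are nested on the overlaps. They extend to regular charts on the sets $N(E_i)$. All the overlaps are $\ft_3$-saturated, and the only sheaf used over $B\times(2,3)$ is contained in $\ft_{j(B)}$. So the assumptions of Lemma~\ref{replace} hold. The resulting F-structure is a refinement, and its chart of rank $3$ is $(U_3\setminus S,\ft_3)$, which is regular.
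\end{proof}

\subsection{Proof of the key proposition: the case of rank two}

We apply Lemma~\ref{special} with $k=2$ and use the notation of Subsection~\ref{setting}, with $\ft=\ft_2$. Now the orbits in $Z$ are circles, and $\partial Z\times[0,4]\subset U_1$. We would like to extend $\ft_1$ over $Z$ as a rational line different from $\fri$. The monodromy and the boundary values may prevent this. The next lemma shows that two lines are always enough.

\begin{lemma}\label{wall}
There are an invariant smooth function $\phi\colon Z\to[-1,1]$ and rational lines $\fl_+,\fl_-\subset\ft$, both different from $\fri$ at every point, with the following properties.
\begin{enumerate}
\item $\fl_+$ is defined over $\{\phi>-1\}$ and $\fl_-$ is defined over $\{\phi<1\}$.
\item Over $\partial Z\times[0,4]$ we have $\phi=1$ and $\fl_+=\ft_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $Z$, choose a basis $e_0,e_1$ of $\Lambda$ with $e_0\in\fri$. A line in $\ft$ different from $\fri$ is spanned by $e_1+se_0$ for a unique real number $s$, its {\it slope}. The line is rational if and only if $s$ is rational. A change of basis changes the slope by
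\begin{equation}\label{affine}
s\longmapsto\pm s+m,\qquad m\in\Z.
\end{equation}
Thus these lines form a flat bundle of affine lines over $Z$.

By Lemma~\ref{complement} this bundle has a flat section over a saturated neighborhood of each orbit. Over $Z\cap U_1$ it has the flat section $\ft_1$. Taking a convex combination of such sections with an invariant partition of unity, we obtain a smooth section $s$ over $Z$. Its local expressions are constant along the orbits, and we can arrange that it is equal to $\ft_1$ over $\partial Z\times[0,4]$.

Since $\partial Z$ has finitely many components, there is a positive integer $q$ such that the slopes of $\ft_1$ over $\partial Z\times[0,4]$ lie in $\frac1q\Z$. Put
\[
\phi=\cos(2\pi qs).
\]
By \eqref{affine} this is a well-defined function on $Z$. Where $\phi>-1$, the set $\frac1q\Z$ has a unique point nearest to $s$, and we let $\fl_+$ be the line with this slope. Where $\phi<1$, the set $\frac1{2q}+\frac1q\Z$ has a unique point nearest to $s$, and we let $\fl_-$ be the line with that slope. Both sets are invariant under \eqref{affine}, so $\fl_\pm$ are well defined. They are locally constant and rational, and (2) holds by the choice of $q$.
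\end{proof}

Fix a regular value $c\in(-1,1)$ of $\phi$ and put $F=\phi^{-1}(c)$. This is a closed saturated surface in $\Int Z_4$. It is foliated by circles, so its components are tori and Klein bottles. For small $\delta$ the flow of $\nabla\phi/|\nabla\phi|^2$ gives an invariant identification
\[
P:=\{|\phi-c|<\delta\}\cong F\times(-\delta,\delta),\qquad P\subset\Int Z_4.
\]
Parallel transport along this flow, for the normal connection, gives an identification $\nu|_P\cong\nu|_F\times(-\delta,\delta)$ which preserves $\ft$ and the norm.

\begin{lemma}\label{enlarge}
There is a chart $(N(P),\hat\ft)$ of rank $3$ with $\ft\subset\hat\ft$. Its fields preserve the norm on $\nu$ and the coordinate in $(-\delta,\delta)$.
\end{lemma}

\begin{proof}
We may assume that $F$ is connected. Along $F$ we have $\ft=\fri\oplus\fl_+$. The monodromy acts on each of these rational lines by $\pm1$, so it is finite. Let $\tilde F\to F$ be a connected finite normal covering such that $\tilde F$ is orientable and the pull-back of $\ft$ is constant. Let $\tilde\nu$ be the pull-back of $\nu|_F$.

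A non-zero section of $\fl_+$ orients the orbits in $\tilde F$. Hence there is a unit vector field $Y$ on $\tilde F$ orthogonal to the orbits, and it is unique up to sign. Let $\hat Y$ be its horizontal lift to $\tilde\nu$ for the normal connection. The flows of $\ft$ preserve the metric, the orbits and the connection. Therefore $\hat Y$ commutes with $\ft$. For the same reason, a covering transformation sends $\hat Y$ to $\pm\hat Y$.

It follows that $\ft\oplus\R\hat Y$ generates an action of $\R^3$ on $\tilde\nu$ by isometric bundle maps. Consider the restriction of this action to the unit circle bundle of $\tilde\nu$, which is a closed connected three-manifold. The line $\fri$ rotates the fibers, while $\fl_+$ and $\hat Y$ project to a frame of $\tilde F$. So the action on the circle bundle is locally free, and hence transitive. Since $\R^3$ is abelian, all points have the same stabilizer, and this stabilizer is a lattice. By linearity it acts trivially on $\tilde\nu$.

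We have obtained an effective action of a three-torus on $\tilde\nu$ which is normalized by the covering group. Extend it to $\tilde\nu\times(-\delta,\delta)$ by the trivial action on the last factor. On the $\varepsilon$-disc bundle, its fundamental vector fields descend to the required sheaf $\hat\ft$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rank2}]
Put $E_\pm=\{x\in\Int Z_2\mid\pm(\phi(x)-c)>0\}$, and consider the three charts
\[
(N(E_+),\fl_+),\qquad(N(E_-),\fl_-),\qquad(N(P),\hat\ft).
\]
The sets $E_+$, $E_-$ and $P$ cover $\Int Z_2$. The first two charts are regular and disjoint, and the orbits of the third have dimension two or three.

We check the assumptions of Lemma~\ref{replace}. We have $\fl_\pm\subset\ft_2\subset\hat\ft$ wherever these sheaves are defined. The sets $N(P)\cap N(E_\pm)$ and $N(P)\cap(U_2\setminus S)$ are defined in $N(P)$ by conditions on the coordinate in $(-\delta,\delta)$ and on the norm. By Lemma~\ref{enlarge} they are $\hat\ft$-saturated. The sets $N(E_\pm)\setminus S$ are $\ft_2$-saturated. Among the three charts only the first meets $N(\partial Z\times(0,3))$. It does so in a $\ft_2$-saturated set on which $\fl_+=\ft_1$.

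Thus Lemma~\ref{replace} gives an F-structure. Its chart of rank $2$ is $(U_2\setminus S,\ft_2)$, so the only chart with singular points is $(N(P),\hat\ft)$, of rank $3$. This is also the only chart whose sheaf is not contained in an old one.
\end{proof}

\begin{remark}
The dimension enters most essentially in Lemma~\ref{enlarge}. In dimension $n$, the same construction along a codimension-two stratum of circle orbits gives a level set $F$ whose orbit space has dimension $n-4$. For $n=4$ there is no direction in $F$ transverse to the orbits. For $n\ge6$ there are such directions, but they need not be generated by a torus action. Theorem~\ref{dimensions} below shows that both difficulties are real.
\end{remark}

\section{Vanishing of the minimal volume}

In this section we apply Theorem~\ref{main} to Riemannian geometry. We use the following results of Cheeger and Gromov.

\begin{theorem}[\cite{CG1,CG2}]\label{CG}
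There is $\epsilon_n>0$ such that the following hold for every closed $n$-manifold $M$.
\begin{enumerate}
\item If $M$ has a metric with $|K|\le1$ whose injectivity radius is less than $\epsilon_n$ at every point, then $M$ has an F-structure of positive rank \textup{\cite[Theorem~0.1]{CG2}}.
\item If $M$ has an F-structure of positive rank, then it has metrics with $|K|\le1$ whose injectivity radius tends uniformly to zero \textup{\cite[Section~4]{CG1}}.
\item If $M$ has a polarized F-structure, then $\MinVol(M)=0$ \textup{\cite[Theorem~3.1]{CG1}}.
\end{enumerate}
\end{theorem}

We may assume $\epsilon_n\le1$. Let $v_n$ be the volume of a ball of radius $\epsilon_n$ in the unit $n$-sphere.

\subsection{The gap conjecture in dimension five}

\begin{theorem}\label{gap}
For a closed five-manifold $M$ the following conditions are equivalent.
\begin{enumerate}
\item $\MinVol(M)<v_5$.
\item $M$ has a metric with $|K|\le1$ whose injectivity radius is less than $\epsilon_5$ at every point.
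\item $M$ has an F-structure of positive rank.
\item $M$ has a polarized F-structure.
\item $\MinVol(M)=0$.
\end{enumerate}
In particular, the minimal volume of a closed five-manifold is either zero or at least $v_5$.
\end{theorem}

\begin{proof}
Suppose that $K\le1$ and that the injectivity radius at some point is at least $\epsilon_5$. By volume comparison, the ball of radius $\epsilon_5$ around that point has volume at least $v_5$. Hence (1) implies (2). The implications from (2) to (3) and from (4) to (5) are parts of Theorem~\ref{CG}. The implication from (3) to (4) is Theorem~\ref{main}, and (5) obviously implies (1).
\end{proof}

\subsection{Other dimensions}

The implication from (2) to (5) is stronger than the gap conjecture. We determine the dimensions in which it holds. The new case is $n=5$; the others follow from the ideas of \cite{CG1,Gromov}, and we include the arguments for completeness.

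\begin{theorem}\label{dimensions}
The following statement is true if and only if $n\in\{1,2,3,5\}$: every closed $n$-manifold which has metrics with $|K|\le1$ and uniformly arbitrarily small injectivity radius has zero minimal volume.
\end{theorem}

We first give a four-dimensional example of the same kind as Januszkiewicz's.

\begin{lemma}\label{J}
There is a closed oriented four-manifold $J$ with an F-structure of positive rank and $\sign(J)\ne0$.
\end{lemma}

\begin{proof}
Consider the elliptic surface obtained by blowing up the nine base points of the pencil $\lambda(x^3+y^3+z^3)+\mu xyz=0$. It has signature $-8$ and four singular fibers, all of type $I_3$. A fibered neighborhood of such a fiber has signature $-2$. By Novikov additivity the complement $J_0$ of the four neighborhoods has signature zero. The translations of the smooth fibers define a regular chart of rank $2$ on $J_0$.

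Over each boundary circle the monodromy is unipotent and fixes the vanishing cycle. The translations in the direction of this cycle make the corresponding boundary component a principal circle bundle over a torus, with Euler number $\pm3$. Let $J$ be obtained from $J_0$ by attaching the four associated disc bundles. The chart extends over them, and its orbits in the zero sections are circles. The four neighborhoods are isomorphic as oriented fibrations, so the four Euler numbers are equal. Hence $\sign(J)=\pm4$.
\end{proof}

The next lemma is an instance of Gromov's smoothing of bounded cocycles \cite[Section~2]{Gromov}.

\begin{lemma}\label{product}
Let $X$ be a closed connected oriented hyperbolic manifold of dimension $d\ge2$. Then $\MinVol(J\times X)>0$.
\end{lemma}

\begin{proof}
Put $M=J\times X$, $n=d+4$ and $\Gamma=\pi_1(X)$, and let $g$ be a metric on $M$ with $|K|\le1$. On the covering $J\times\mathbb H^d$ take a smooth function $r$ with $|dr|\le2$ which differs by at most $1$ from the $g$-distance to a base point. By Bishop's inequality, the series $\sum_\gamma e^{-nr(\gamma^{-1}x)}$ has tails which tend to zero uniformly in $x$ as we discard the terms with $r\le R$ and let $R\to\infty$. By cocompactness its sum has a positive lower bound.

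Let $\chi\colon\R\to[0,1]$ be a smooth function with $|\chi'|\le2$ which is $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Put $u=e^{-nr}\chi(r-R)$ and $u_\gamma=u\circ\gamma^{-1}$. Then $|du|\le2nu$ where $r<R$, and $|du|\le2nu+4e^{-nr}$ everywhere. For large $R$ we therefore have $\sum_\gamma|du_\gamma|\le(2n+1)\sum_\gamma u_\gamma$. The functions $\psi_\gamma=u_\gamma/\sum_{\gamma'}u_{\gamma'}$ form a locally finite equivariant partition of unity with $\sum_\gamma|d\psi_\gamma|\le4n+2$.

Fix $o\in\mathbb H^d$, and let $w(\gamma_0,\ldots,\gamma_d)$ be the signed volume of the geodesic simplex with vertices $\gamma_0o,\ldots,\gamma_do$. This alternating cocycle represents the volume class of $X$, and since $d\ge2$ it is bounded by a constant depending only on $d$. The corresponding Whitney form
\[
\beta=\sum_{\gamma_0,\ldots,\gamma_d}w(\gamma_0,\ldots,\gamma_d)\,\psi_{\gamma_0}\,d\psi_{\gamma_1}\wedge\cdots\wedge d\psi_{\gamma_d}
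\]
descends to a closed form on $M$ which represents the pull-back of the volume class. Its pointwise norm is bounded in terms of $n$, and so is that of the first Pontryagin form $p_1(g)$. By the signature theorem,
\[
3\,|\sign(J)|\,\Vol(X)=\Bigl|\int_Mp_1(g)\wedge\beta\Bigr|\le C_n\Vol(M,g),
\]
where $C_n$ depends only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dimensions}]
For $n=5$ the statement is contained in Theorem~\ref{gap}. For $n\le2$ there is no singular orbit by \eqref{slice}. For $n=3$ the only possibility is $(k,h)=(2,1)$, and such an orbit is special, so Lemma~\ref{special} gives a polarized structure. In these cases the statement follows from Theorem~\ref{CG}.

The manifolds $J$ and $J\times X$ have F-structures of positive rank, and so they satisfy the hypothesis by Theorem~\ref{CG}~(2). The minimal volume of $J$ is positive, because its first Pontryagin number is non-zero and is bounded by a constant times the volume. The minimal volume of $J\times X$ is positive by Lemma~\ref{product}. Since closed oriented hyperbolic manifolds exist in every dimension $d\ge2$, the statement is false for $n=4$ and for all $n\ge6$.
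\end{proof}

\begin{remark}
The enlargement in Lemma~\ref{enlarge} cannot be avoided. Give $J\times S^1$ the F-structure pulled back from $J$. A polarized structure made of subsheaves of it would restrict to a polarized structure on $J$, which is impossible because $\MinVol(J)>0$. Thus, in contrast with dimension three, the polarized structure of Theorem~\ref{main} cannot always be found inside the given one.
\end{remark}

\end{document}
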